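\documentclass{amsart}
\usepackage{amsmath,amssymb,tikz}
\usetikzlibrary{decorations.markings}
\tikzset{->-/.style={decoration={markings,mark=at position .55 with {\arrow{>}}},postaction={decorate}}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\He}{\mathcal H}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Wr}{Wr}

\title[Quantum Networks and Chern--Simons Theory]{Quantum Networks and Complete Integrability of $SU(n)$ Chern--Simons Theory}
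\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We quantize the noncommutative networks of S.~Arthamonov, N.~Ovenhouse and M.~Shapiro. Boundary measurements become tangles, satisfy an $R$-matrix relation, and produce commuting Hamiltonians in the HOMFLYPT skein algebra. We then show that one of these networks makes $SU(n)$ Chern--Simons theory completely integrable. For a pants decomposition of a closed surface of genus $g$ we obtain $(g-1)(n^2-1)$ explicit linear combinations of webs, independent of the level. At every level they act on the space of conformal blocks as commuting normal operators with one-dimensional joint eigenspaces. This resolves all fusion multiplicities and extends the orthogonal spin network basis from $SU(2)$ to $SU(n)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper continues the study of integrable systems attached to directed networks. For networks on a cylinder with commuting weights, M.~Gekhtman, M.~Shapiro and A.~Vainshtein \cite{GSV} showed that the boundary measurement matrix $B(u)$ obeys an $r$-matrix Poisson bracket. Quantum versions, with weights in a quantum torus, appear in \cite{GK,CS}. Building on \cite{Ov}, S.~Arthamonov, N.~Ovenhouse and M.~Shapiro \cite{AOS} found an $r$-matrix formula for noncommutative weights. They deduced that the traces of powers of $B(u)$ commute in the Goldman Lie algebra of a surface built from the network. They also asked whether the induced systems on moduli spaces of rank $n$ connections have enough Hamiltonians to be completely integrable. For certain punctured surfaces, R.~Kenyon and N.~Ovenhouse \cite{KO} obtained Liouville integrable systems on such moduli spaces by comparison with the dimer model.

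Here we consider the quantum form of this question. The Goldman bracket is quantized by the skein algebra \cite{Tu1}. The moduli space of flat $SU(n)$ connections on a surface $\Sigma$ is quantized, at level $k$, by the space of conformal blocks $Z(\Sigma)$, which is the Hilbert space of Chern--Simons theory. A family of commuting observables is complete if its joint eigenspaces in $Z(\Sigma)$ are lines.

For $n=2$ the curves of a pants decomposition form such a family. Its eigenbasis is the spin network basis \cite{BHMV}, and its classical counterpart is the real polarization of L.~Jeffrey and J.~Weitsman \cite{JW}. For $n\geqslant3$ the curves do not suffice: each pair of pants contributes a multiplicity space $\Hom(V_\nu,V_\lambda\otimes V_\mu)$, and the dimensions of these spaces are unbounded as $k$ grows. Finding natural operators which resolve the multiplicities is an instance of the \emph{missing label problem}. See \cite{CPV} for $\mathfrak{su}_3$, where the questions of $q$-deformation and of higher rank are raised, and \cite{Wei} for a symplectic approach. For ordinary tensor products of $\mathfrak{gl}_n$-modules, E.~Mukhin, V.~Tarasov and A.~Varchenko \cite{MTV1} proved that the higher Gaudin Hamiltonians have simple spectrum. This is the closest earlier result. It concerns the limit $k=\infty$, and we know of no analogue at finite level for $n\geqslant3$.

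We have two main results. First, we lift the $r$-matrix formula and the commuting Hamiltonians of \cite{AOS} to the HOMFLYPT skein algebra, for all acyclic perfect cylindrical networks (Theorems \ref{th:RBB} and \ref{th:commute}). Second, we show that a network with four vertices supplies exactly the missing labels (Theorem \ref{th:main}). It gives $\binom{n-1}2$ operators
\[
H_{a,r}(s)=\sum_{b=0}^r s^b\,\Theta_a(r-b,b),\qquad 0<r<a<n,
\]
on a pair of pants, where $\Theta_a(b_1,b_2)$ is the web of Figure \ref{fig:web} and $s$ is any transcendental number of modulus one. Together with the curve operators, they commute, are normal, and have simple joint spectrum on $Z(\Sigma)$ for all $n$ and $k$. On a closed surface of genus $g\geqslant2$ there are $(g-1)(n^2-1)$ operators in total, which is half the dimension of the moduli space.

The general strategy, to combine cyclicity with self-adjointness and to describe the spectrum by Wronskians, comes from \cite{MTV1}. We prove cyclicity at a root of unity by using the duality of the double affine Hecke algebra. The link between commuting Hamiltonians and the center of a Cherednik algebra goes back to \cite{MTV2}. Lemma \ref{lem:dim} is an analogue of results of \cite{EG,Ob}, and our use of induced modules is modelled on \cite{Be}. The fusion arguments are the standard ones of the quantum inverse scattering method (see \cite{CFRS}); transfer matrices in Hecke algebras were studied in \cite{IK}.

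The paper is organized as follows.

In Section 2 we recall skein algebras and conformal blocks. In Section 3 we prove the $R$-matrix relation, and in Section 4 we construct the commuting Hamiltonians. In Section 5 we state the completeness theorem and reduce it to the existence of a cyclic vector. In Section 6 we describe the spectrum of an auxiliary family of networks by rational curves in a Grassmannian. In Section 7 we use this description to produce the cyclic vector.

\section{Skein Algebras and Conformal Blocks}

\subsection{A Review of Skein Algebras}

Fix a field of characteristic zero and nonzero elements $q,\kappa$ of it, and put
\[
t=q^2,\qquad z=q-q^{-1}\neq0,\qquad [a]=(q^a-q^{-a})/z.
\]
For an oriented surface $\Sigma$, the HOMFLYPT skein algebra $\Sk(\Sigma)$ is spanned by framed oriented links in $\Sigma\times[0,1]$. A positive crossing $\sigma$ satisfies $\sigma-\sigma^{-1}=z$, a positive curl equals $\kappa$, and the unknot equals $(\kappa-\kappa^{-1})/z$. In a product, the first factor lies above the second. We impose the same relations on tangles.

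Braids on $a$ strands span the Hecke algebra $\He_a$, with generators $\sigma_1,\dots,\sigma_{a-1}$. If $[a]!\neq0$, it is semisimple and contains the antisymmetrizer $A_a$ and the symmetrizer $S_a$. These are the central idempotents on which every $\sigma_p$ acts by $-q^{-1}$ and by $q$ respectively.

\subsection{Conformal Blocks}\label{sec:blocks}

In this subsection and in Sections 5--7 the ground field is $\C$ and
\[
n\geqslant2,\qquad k\geqslant1,\qquad \ell=n+k,\qquad q=e^{\pi\sqrt{-1}/\ell},\qquad\kappa=q^n.
\]
Call $\lambda\in\mathbb Z^n$ \emph{admissible} if $\lambda_1\geqslant\dots\geqslant\lambda_n\geqslant\lambda_1-k$, and write $|\lambda|=\sum\lambda_i$. The simple objects $V_\lambda$ of the unitary modular category of $SU(n)$ at level $k$ are indexed by admissible weights modulo $(1,\dots,1)$. Let $V$ be the vector object. We use the following standard facts \cite{We1,We2,Bl,Tu2}.

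\begin{enumerate}
\item[(C1)] The object $V_\lambda\otimes V$ is the direct sum of the $V_{\lambda+\varepsilon_i}$ with $\lambda+\varepsilon_i$ admissible. The braiding multiplied by $q^{1/n}$ defines a surjection $\He_m\to\End(V^{\otimes m})$. The images $\Lambda^a$ of $A_a$ and $\Sym^a$ of $S_a$ vanish for $n<a<\ell$ and for $k<a<\ell$ respectively. The objects $\Lambda^n$ and $\Sym^k$ are invertible, and $(\Lambda^a)^*\cong\Lambda^{n-a}$.
\item[(C2)] A compact oriented surface $\Sigma$ whose boundary components are colored by simple objects has a Hilbert space $Z(\Sigma)$, on which colored ribbon graphs in $\Sigma\times[0,1]$ act. A pants decomposition presents $Z(\Sigma)$ as the orthogonal sum, over colorings of the cutting curves, of tensor products of the spaces of the pants. A graph contained in one pair of pants acts on the corresponding factor. The eigenvalues of a cutting curve labelled by $\Lambda^1,\dots,\Lambda^{n-1}$ determine its color.
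\end{enumerate}

A \emph{web} is an oriented trivalent graph without crossings whose edges have labels in $\{0,\dots,n\}$, the flow being conserved at each vertex. An edge labelled $a$ stands for $a$ parallel strands with $A_a$ inserted. A vertex with labels $a,b,a+b$ carries the factor $\qbin{a+b}a^{1/2}$, so that merging is adjoint to splitting.

\begin{enumerate}
\item[(C3)] The adjoint of the operator of a link is the operator of its mirror image with reversed orientation. This antilinear operation fixes $A_a$. Hence the adjoint of a web on $\Sigma$ is the same web with all arrows reversed.
\item[(C4)] Let $E^{(c)}\colon\Lambda^i\otimes\Lambda^j\to\Lambda^{i+c}\otimes\Lambda^{j-c}$ be the web with one rung labelled $c$, and let $F^{(c)}$ be the web with the rung in the opposite direction. Put $E=E^{(1)}$ and $F=F^{(1)}$. Then $E^c=[c]!\,E^{(c)}$, $F^c=[c]!\,F^{(c)}$, and $EF-FE=[i-j]$ on $\Lambda^i\otimes\Lambda^j$ \cite{CKM}.
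\end{enumerate}

Let $\Sigma$ be a disk with holes colored $\lambda^1,\lambda^2,\dots$ and outer color $\nu$. Then $Z(\Sigma)=\Hom(V_\nu,\bigotimes V_{\lambda^i})$, and the holes may be pictured as upward strands. If this space is nonzero, we can and do choose $\nu$ with $|\nu|=\sum|\lambda^i|$. In the \emph{$GL$ normalization} the braiding of $V_\lambda$ with $V_\mu$ is multiplied by $q^{|\lambda||\mu|/n}$, and the twist is changed accordingly. Then $\Sk(\Sigma)$ acts on $Z(\Sigma)$, and we have:

\begin{enumerate}
\item[(C5)] The double braiding of $V_\lambda$ and $V$ acts on $V_{\lambda+\varepsilon_i}$ by $t^{\lambda_i+1-i}$. A counterclockwise loop labelled $\Lambda^a$ around $V_\lambda$ acts by the $a$-th elementary symmetric function of the $n$ distinct numbers $q^{n+1}t^{\lambda_i-i}$.
\end{enumerate}

\section{$R$-Matrix Relation for Cylindrical Networks}

\subsection{Quantum Boundary Measurements}

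A \emph{network} will mean an acyclic perfect cylindrical network in the sense of \cite{AOS}. It is a directed graph on a cylinder with univalent sources on one boundary circle and univalent sinks on the other. Its internal vertices are trivalent, and are white (one incoming edge) or black (one outgoing edge). A fixed cut joins the two circles. Looking along the flow, we number the sources and the sinks from right to left, starting at the cut.

By \cite[Section 4]{AOS}, every network is a concatenation of elementary ones. An elementary network consists of parallel edges together with one white vertex, or one black vertex, or one crossing of the cut. We also allow scalar weights on edges.

The \emph{twisted ribbon surface} of a network $\Gamma$ is the oriented thickening of $\Gamma$ whose orientation agrees with that of the cylinder at white vertices and is opposite to it at black vertices. Each source or sink becomes a boundary interval. Let $b_{ij}(u)$ be the sum of all directed paths from source $i$ to sink $j$, regarded as vertically framed arcs on this surface. A path is multiplied by its edge weights, by $u$ for each crossing of the cut from right to left, and by $u^{-1}$ for each opposite crossing.

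\begin{definition}
The matrix $B(u_1,\dots,u_a)$ has rows indexed by $a$-tuples of sources and columns indexed by $a$-tuples of sinks. Its entry in position $(i_1\dots i_a),(j_1\dots j_a)$ is obtained by stacking the \emph{layers} $b_{i_1j_1}(u_1),\dots,b_{i_aj_a}(u_a)$ from bottom to top.
\end{definition}

Endpoints may slide vertically, so only the order of the endpoints over one and the same interval matters. Entries are multiplied by concatenation, written from left to right. The matrix of a concatenation of networks is then the product of their matrices.

\subsection{The $R$-Matrix}

For $N$ parallel edges, define a matrix $G$ indexed by pairs, with nonzero entries
\[
G_{(ii),(ii)}=\sigma,\qquad G_{(ij),(ji)}=1\quad(i\neq j),\qquad G_{(ij),(ij)}=z\quad(i>j).
\]
This is the gluing of $N$ Hecke symmetries, as in \cite{MM}. Let $G_p$ denote $G$ acting on layers $p$ and $p+1$.

The $G_p$ satisfy the relations of $\He_a$. Indeed, $\He_a$ is a free right module over any parabolic subalgebra. A basis is given by the minimal positive braids that sort the rearrangements of a fixed tuple, and in this basis $G_p$ is the matrix of left multiplication by $\sigma_p$. We therefore regard elements of $\He_a$ as matrices. Put
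\[
R(u,v)=vG-uG^{-1}=(v-u)G+zu.
\]
By the Hecke relations, $R$ satisfies the Yang--Baxter equation, and $R(v,u)R(u,v)$ is a nonzero scalar polynomial.

\begin{theorem}\label{th:RBB}
For every network,
\begin{equation}\label{eq:RBB}
R(u,v)\,B(u,v)=B(v,u)\,R(u,v),
\end{equation}
where the first $R$ acts on the sources and the second on the sinks.
\end{theorem}

\begin{proof}
The relation is preserved by concatenation and holds for diagonal scalar matrices, so it suffices to consider elementary networks.

For a network with one vertex, $B$ does not depend on $u,v$, and we must show that $GB=BG$. If the two layers follow the same path, the crossing slides along the ribbon. If they lie on different components, their heights can be exchanged freely and the order of their indices is the same at both ends. It remains to treat the case when the layers use different branches of the vertex. Call the branches $1$ and $2$.

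At a white vertex branch $1$ is on the right. If $e$ is the entry in column $(12)$, then the entry in column $(21)$ is $\sigma e$, and
\[
\sigma\begin{pmatrix}e&\sigma e\end{pmatrix}=\begin{pmatrix}e&\sigma e\end{pmatrix}\begin{pmatrix}0&1\\1&z\end{pmatrix}.
\]
At a black vertex the orientation is reversed, so branch $1$ is on the left. If $e$ is the entry in row $(12)$, then the entry in row $(21)$ is $e\sigma$, and
\[
\begin{pmatrix}0&1\\1&z\end{pmatrix}\begin{pmatrix}e\\e\sigma\end{pmatrix}=\begin{pmatrix}e\\e\sigma\end{pmatrix}\sigma.
\]

Finally, a crossing of the cut sends $i$ to $i+1$ for $i<N$ and sends $N$ to $1$ with weight $u$, or is inverse to this. Conjugation by it preserves the entries of $R$ in positions $(ii),(ii)$ and $(ij),(ji)$. The entry in position $(ij),(ij)$ is $zv$ for $i>j$ and $zu$ for $i<j$. The order of the indices changes only for the pairs $(Nj)$ and $(jN)$, where \eqref{eq:RBB} reads $zv\cdot u=v\cdot zu$ and $zu\cdot v=u\cdot zv$.
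\end{proof}

\section{Quantum Trace Hamiltonians}

Let $\Gamma$ have equally many sources and sinks. Glue each sink interval to the corresponding source interval, and call the resulting oriented surface $\widehat\Sigma_\Gamma$. For a matrix $Y$ of tangles, let $\tr Y\in\Sk(\widehat\Sigma_\Gamma)$ be the sum of the closures of its diagonal entries. Then $\tr(hY)=\tr(Yh)$ for $h\in\He_a$.

\begin{definition}
Write $B_a(u)=B(u,tu,\dots,t^{a-1}u)$. For $[a]!\neq0$ put
\[
T_a(u)=\tr\big(B_a(u)A_a\big),\qquad T'_a(u)=\tr\big(S_aB_a(u)\big),\qquad T_0=T'_0=1.
\]
\end{definition}

Relation \eqref{eq:RBB} applies to any two adjacent layers. Since $R(tu,u)$ is a nonzero multiple of $A_2$, it gives $S_2B(u,tu)A_2=0$. Consequently
\begin{equation}\label{eq:Manin}
B_a(u)A_a=A_aB_a(u)A_a,\qquad S_aB_a(u)=S_aB_a(u)S_a.
\end{equation}

\begin{theorem}\label{th:commute}
If $[a]!\,[b]!\neq0$, then $T_a(u)T_b(v)=T_b(v)T_a(u)$ in $\Sk(\widehat\Sigma_\Gamma)[u^{\pm1},v^{\pm1}]$. If $r\geqslant1$ and $[r]!\neq0$, then
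\begin{equation}\label{eq:Koszul}
\sum_{a=0}^r(-1)^a\,T'_{r-a}(t^au)\,T_a(u)=0.
\end{equation}
In particular, the coefficients of all $T_a$ and $T'_a$ commute.
\end{theorem}

\begin{proof}
\underline{\textit{Step I:}} Commutativity. Let $B$ have the parameters $u,\dots,t^{a-1}u$, $v,\dots,t^{b-1}v$, and let $e=A_a\otimes A_b$. Let $B'$ and $e'$ be obtained by interchanging the two blocks. The product $\mathcal R$ of the $ab$ matrices $R$ that interchange the blocks is invertible over rational functions of $u,v$, and $\mathcal RB=B'\mathcal R$.

By the Yang--Baxter equation, an antisymmetrizer $R(tw,w)$ of two adjacent layers in one block can be moved from the right of $\mathcal R$ to its left, at the cost of permuting the parameters in $\mathcal R$. Hence $\mathcal Re=e'\mathcal Re$. Up to a scalar, $\mathcal R^{-1}$ is a product of the same kind, so $\mathcal R^{-1}e'=e\mathcal R^{-1}e'$. Thus $f=\mathcal R^{-1}e'\mathcal R$ satisfies $fe=e$ and $ef=f$. Using \eqref{eq:Manin}, we get
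\[
\tr(B'e')=\tr(Bf)=\tr(Bef)=\tr(eBef)=\tr(Befe)=\tr(Be).
\]
The two ends are $T_a(u)T_b(v)$ and $T_b(v)T_a(u)$.

\underline{\textit{Step II:}} Identity \eqref{eq:Koszul}. Put $e_a=A_a\otimes S_{r-a}$ and $d_a=e_{a-1}e_a=(1\otimes S_{r-a+1})(A_a\otimes1)\neq0$. By Pieri's rule, $e_a\He_r$ is the sum of the simple modules of the hooks with $a$ and with $a+1$ rows, where these exist. So the maps $d_a\colon e_a\He_r\to e_{a-1}\He_r$ form a split exact complex. Choose $h_a\in e_a\He_re_{a-1}$ with $e_a=h_ad_a+d_{a+1}h_{a+1}$, where $d_0=d_{r+1}=0$.

Let $Y_a=e_aB_r(u)e_a$. By \eqref{eq:Manin}, both $d_aY_a$ and $Y_{a-1}d_a$ are equal to $(1\otimes S_{r-a+1})B_r(u)(A_a\otimes1)$. Therefore
\[
T'_{r-a}(t^au)T_a(u)=\tr Y_a=\tr(Y_ah_ad_a)+\tr(Y_{a+1}h_{a+1}d_{a+1}),
\]
and the alternating sum telescopes. Finally, \eqref{eq:Koszul} expresses the $T'_r$ recursively through the $T_a$.
\end{proof}

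\begin{remark}
We have $R(u,v)/(v-u)=P+z\rho$, where $P$ is the flip on pairs of distinct indices and $(\sigma+\sigma^{-1})/2$ on the others. The matrix $\rho$ is diagonal, with entries $\frac u{v-u}$, $\frac{v+u}{2(v-u)}$, $\frac v{v-u}$ for $i<j$, $i=j$, $i>j$. These are the coefficients of the $r$-matrix of \cite{AOS}. At $q=1$ the series $\sum_a(-w)^aT_a(u)$ becomes $\exp(-\sum_j w^j\tr B(u)^j/j)$. In this sense the $T_a$ quantize the Hamiltonians of \cite{AOS}.
\end{remark}

\section{Hamiltonians on a Pair of Pants}

\subsection{Chains and Webs}

The concatenation of a white vertex, a crossing of the cut and a black vertex has one source and one sink. Concatenating $m$ copies, with scalar weights $x_i$, we obtain the \emph{chain} with
\[
b_{11}(u)=(\alpha_1+ux_1\beta_1)\cdots(\alpha_m+ux_m\beta_m).
\]
Its surface $\widehat\Sigma_\Gamma$ is an annulus with $m$ holes along the core. The core runs counterclockwise. The arc $\alpha_i$ passes the $i$-th hole on the outer side, and $\beta_i$ passes it on the inner side.

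Take $m=2$ and $(x_1,x_2)=(1,s)$, and fill the inner boundary with a disk. This gives a pair of pants. Let $\Theta_a(b_1,b_2)$, for $0\leqslant b_1,b_2\leqslant a\leqslant n$, be the web on the left of Figure \ref{fig:web}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.85,font=\small]
\draw[->-] (0.7,0.8)--node[above]{$a$}(-0.7,0.8);
\draw[->-] (-0.7,0.8)--node[right]{$b_1$}(-0.7,-0.8);
\draw[->-] (-0.7,-0.8)--node[below]{$a$}(0.7,-0.8);
\draw[->-] (0.7,-0.8)--node[left]{$b_2$}(0.7,0.8);
\draw[->-] (-0.7,0.8)..controls(-2.8,1.9)and(-2.8,-1.9)..(-0.7,-0.8);
\draw[->-] (0.7,-0.8)..controls(2.8,-1.9)and(2.8,1.9)..(0.7,0.8);
\draw[fill=gray!30] (-1.5,0) circle(0.27) node{$1$};
\draw[fill=gray!30] (1.5,0) circle(0.27) node{$2$};
\node at (-1.7,1.3){$a-b_1$};
\node at (1.7,1.3){$a-b_2$};
\begin{scope}[shift={(6.5,0)}]
\draw[->-] (-0.7,0.8)--node[above]{$c$}(0.7,0.8);
\draw[->-] (-0.7,-0.8)--(-0.7,0.8);
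\draw[->-] (0.7,-0.8)--node[below]{$c$}(-0.7,-0.8);
\draw[->-] (0.7,-0.8)--(0.7,0.8);
\draw[->-] (-0.7,0.8)..controls(-2.8,1.9)and(-2.8,-1.9)..(-0.7,-0.8);
\draw[->-] (0.7,0.8)..controls(2.8,1.9)and(2.8,-1.9)..(0.7,-0.8);
\draw[fill=gray!30] (-1.5,0) circle(0.27) node{$1$};
\draw[fill=gray!30] (1.5,0) circle(0.27) node{$2$};
\node at (-1.7,1.3){$i$};
\node at (1.7,1.3){$j$};
\end{scope}
\end{tikzpicture}
\caption{The web $\Theta_a(b_1,b_2)$ and the closure of $F^{(c)}E^{(c)}$.}
\label{fig:web}
\end{figure}

\begin{lemma}\label{lem:web}
For $0\leqslant a\leqslant n$ we have $T_a(u)=\sum_r(q^{a-1}u)^rH_{a,r}(s)$, where
\[
H_{a,r}(s)=\sum_{b_1+b_2=r}s^{b_2}\,\Theta_a(b_1,b_2).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Manin} we may insert $A_a$ before and after each hole. Suppose that a set $I$ of $b$ layers passes a hole on the inner side. The resulting tangle is the crossingless one conjugated by a braid, and the antisymmetrizers absorb the conjugation. It remains to note that $\sum_{|I|=b}\prod_{p\in I}t^{p-1}=q^{b(a-1)}\qbin ab$.
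\end{proof}

\subsection{The Completeness Theorem}

\begin{theorem}\label{th:main}
Let $\Sigma$ be a compact oriented surface with colored boundary and a pants decomposition, and identify each pair of pants with the one above. Let $s$ be transcendental with $|s|=1$. Consider
\begin{itemize}
\item the cutting curves labelled by $\Lambda^a$, $0<a<n$;
\item the elements $H_{a,r}(s)$, $0<r<a<n$, in each pair of pants.
\end{itemize}
For all $n\geqslant2$ and $k\geqslant1$, they act on $Z(\Sigma)$ as commuting normal operators with one-dimensional joint eigenspaces. For fixed $n$ and $k$, the same holds for all but finitely many $s$ on the unit circle.
\end{theorem}

Thus these operators determine an orthonormal basis of $Z(\Sigma)$, uniquely up to phases. For a closed surface of genus $g$ their number is $(3g-3)(n-1)+(2g-2)\binom{n-1}2=(g-1)(n^2-1)$.

Color holes $1$ and $2$ by $\mu$ and $\lambda$, and put
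\[
W=\Hom(V_\nu,V_\lambda\otimes V_\mu).
\]
Passing to the $GL$ normalization multiplies $\Theta_a(b_1,b_2)$ by $q^{2((a-b_1)|\mu|+(a-b_2)|\lambda|)/n}$. This only rescales each $H_{a,r}$ and multiplies $s$ by a root of unity, so we may use either normalization. In particular, by Theorem \ref{th:commute}, the operators $H_{a,r}(s)$ on $W$ commute for every fixed $s$. We will deduce Theorem \ref{th:main} from the following two statements.

\begin{proposition}\label{prop:normal}
If $|s|=1$, the operators $H_{a,r}(s)$ on $W$ are normal.
\end{proposition}

\begin{theorem}\label{th:cyclic}
The algebra generated by the $H_{a,r}(0)$ has a cyclic vector in $W$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:normal}]
It suffices to show that the span of all $H_{a,r}(s)$, $0\leqslant a\leqslant n$, is closed under taking adjoints. We use the $SU(n)$ normalization. For $f\in\End(\Lambda^i\otimes\Lambda^j)$, let $\cl_{ij}f$ be obtained by closing the left strand around hole $1$ and the right strand around hole $2$. Put $c=n-a$, $i=a-b_1$ and $j=c+b_2$. We claim that
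\begin{equation}\label{eq:ladder}
\Theta_a(b_1,b_2)=\cl_{ij}\big(F^{(c)}E^{(c)}\big),\qquad
\Theta_a(b_1,b_2)^*=\cl_{n-i,n-j}\big(E^{(c)}F^{(c)}\big).
\end{equation}

The central square of the web has the form $f^*f$, where $f$ is its lower half. Use unitary isomorphisms $(\Lambda^p)^*\cong\Lambda^{n-p}$ to orient the edges as on the right of Figure \ref{fig:web}. Each vertex lies in a one-dimensional space of invariants, indexed by three labels with $p_1+p_2+p_3=n$. Its squared norm is $[n]!/([p_1]!\,[p_2]!\,[p_3]!)$, whichever edge is regarded as the sum of the other two. So $f$ becomes $E^{(c)}$ up to a phase, and the phase cancels in $f^*f$. This proves the first formula. The second follows in the same way from (C3).

For an integer $h$ and a polynomial $g$, put $K_h(g)=\sum_{i-j=h}s^j\cl_{ij}g(FE)$. By (C4), each of $F^{(c)}E^{(c)}$ and $E^{(c)}F^{(c)}$ acts on $\Lambda^i\otimes\Lambda^j$ as a polynomial of degree exactly $c$ in $FE$, whose coefficients depend only on $c$ and $i-j$. Also $E^{(c)}$ vanishes unless $i\leqslant a$ and $j\geqslant c$. Since $i-j=2a-n-r$, the first formula in \eqref{eq:ladder} shows that the $H_{a,r}(s)$ span the same space as the $K_h(g)$ with $\deg g\leqslant n$. Since $\bar s^{\,j}=s^{-n}s^{n-j}$, the second formula shows that $H_{a,r}(s)^*$ lies in this space.
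\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}, assuming Theorem \ref{th:cyclic}]
By (C2) it is enough to treat the space $W$. The element $H_{a,r}(0)$ vanishes for $r>a$. For $r=0$, $r=a$ or $a=n$ it reduces to a boundary loop, and acts by a scalar. So the operators with $0<r<a<n$ already have a cyclic vector at $s=0$.

The space $W$ and the web operators are defined over $\overline{\mathbb Q}$. Choose a cyclic vector over $\overline{\mathbb Q}$, and monomials in these $H_{a,r}(0)$ which take it to a basis. The same monomials in the $H_{a,r}(s)$ give vectors whose determinant is a nonzero element of $\overline{\mathbb Q}[s]$. Away from its roots the vector is still cyclic. Commuting normal operators with a cyclic vector have one-dimensional joint eigenspaces. For fixed $n$ and $k$ there are only finitely many spaces $W$.
\end{proof}

The next two sections prove Theorem \ref{th:cyclic}. From now on we use the $GL$ normalization.

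\section{Chains and Rational Curves in a Grassmannian}\label{sec:chains}

Fix admissible $\lambda,\nu$ with $m=|\nu|-|\lambda|\geqslant2$. Consider the chain with $m$ holes and with variable weights $x_1,\dots,x_m$. Fill each hole with an upward strand. Then $T_a(u)$ has coefficients in $\mathcal A[x]$, where $\mathcal A$ is the skein algebra of tangles in the thickened annulus with $m$ incoming points at the bottom and $m$ outgoing points at the top. Coloring the inner boundary by $\lambda$ and the outer one by $\nu$, we obtain an action of $\mathcal A$ on
\[
M=M_{\lambda}^{\nu}=\Hom(V_\nu,V_\lambda\otimes V^{\otimes m}).
\]
We assume that $M\neq0$.

\subsection{The Difference Operator}

For $I\subset\{1,\dots,m\}$, let $\gamma_I$ be the loop along the core which passes the strands in $I$ on the inner side and the others on the outer side. Write $x^I=\prod_{i\in I}x_i$, and put
\[
\chi(u)=\prod_{i=1}^m(1+ux_i),\qquad D_a(u)=\sum_Iu^{|I|}x^I\gamma_I(\Lambda^a),\qquad 0\leqslant a\leqslant n.
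\]
In particular, $D_0=\chi$.

\begin{lemma}\label{lem:fusion}
For $1\leqslant a\leqslant n$ we have $T_a(u)=\chi(tu)\cdots\chi(t^{a-1}u)D_a(u)$, and
\begin{equation}\label{eq:exchange}
(x_i\sigma_i^{-1}-x_{i+1}\sigma_i)\,D_a(u)\big|_{x_i\leftrightarrow x_{i+1}}=D_a(u)\,(x_i\sigma_i^{-1}-x_{i+1}\sigma_i).
\end{equation}
On $M$, for some nonzero constants $c,c'$,
\[
D_n(u)=c\,\chi(t^{-1}u),\qquad T'_k(u)=c'\,\chi(t^ku)\prod_{p=0}^{k-2}\chi(t^pu).
\]
\end{lemma}

\begin{proof}
Seen from outside the annulus, layer $p$ crosses the $i$-th strand by $\sigma+t^{p-1}y\sigma^{-1}$, where $y=ux_i$. Suppose that $t^py=-1$ with $1\leqslant p<a$. Then the crossing in layer $p+1$ is a multiple of the smoothing. The crossing in layer $p$ is a multiple of $S_2$, and its two outgoing ends continue as layers $p$ and $p+1$. So the tangle is annihilated by $A_a$.

The $a$ layers followed by $A_a$ form a polynomial of degree $a$ in $y$, and we have found $a-1$ of its roots. Comparing the extreme coefficients, we see that it equals
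\[
\prod_{p=1}^{a-1}(1+t^py)\cdot(\sigma^++y\sigma^-)A_a,
\]
where in $\sigma^+$ and $\sigma^-$ all layers pass on the outer and on the inner side respectively. By \eqref{eq:Manin} we may insert $A_a$ after each strand, which gives the formula for $T_a$. The Yang--Baxter equation, applied to each layer, gives \eqref{eq:exchange} for $T_a$, and hence for $D_a$.

Similarly, if $t^{p-1}y=-1$ with $1\leqslant p<k$, then layer $p$ is a smoothing and layer $p+1$ antisymmetrizes two incoming layers. So $k$ layers preceded by $S_k$ give $\prod_{p=0}^{k-2}(1+t^py)\cdot S_k(\sigma^++t^{k-1}y\sigma^-)$. Finally, by (C1) and (C5), on $M$ we have $\sigma^-=t^{-1}\sigma^+$ for $\Lambda^n$ and $\sigma^-=t\sigma^+$ for $\Sym^k$. A loop labelled by an invertible object around $V_\nu$ is a nonzero scalar.
\end{proof}

Let $\mathcal O$ be the ring of symmetric Laurent polynomials in $x_1,\dots,x_m$, and let
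\[
\widetilde M=\C[x_1^{\pm1},\dots,x_m^{\pm1}]\otimes M.
\]
This is a free $\mathcal O$-module of finite rank. Let $\T\subset\End_{\mathcal O}\widetilde M$ be the algebra generated by $\mathcal O$ and the coefficients of the $D_a(u)$. By Theorem \ref{th:commute} it is commutative, and it contains the coefficients of $T'_b(u)$ for $b<\ell$. Put $X=\operatorname{Spec}\T$.

\begin{lemma}\label{lem:generic}
The scheme $X$ is reduced, and each of its components is finite and dominant over $\operatorname{Spec}\mathcal O$. On each component $\widetilde M$ has generic rank $m!$.
\end{lemma}

\begin{proof}
Divide the coefficient of $u^{m-j}$ in $D_1(u)$ by $x_{j+1}\cdots x_m$. As all $x_i/x_{i+1}\to0$, it tends to the loop $\gamma_{\{j+1,\dots,m\}}(V)$. These loops are diagonal in the basis of $M$ indexed by admissible paths $\lambda=\lambda^0,\dots,\lambda^m=\nu$. By (C5), their eigenvalues are proportional to $\sum_it^{\lambda^j_i-i}$, and consecutive differences determine the path. So some $\C$-linear combination $y$ of the coefficients of $D_1$ has distinct eigenvalues on $\C(x)\otimes M$.

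Every element of $\T$ commutes with $y$, so it is a unique polynomial in $y$ over $\C(x)$ of degree less than $\dim M$. By \eqref{eq:exchange}, this polynomial and the characteristic polynomial of $y$ have symmetric coefficients. If $K$ is the fraction field of $\mathcal O$, it follows that $K\otimes\T=K[y]$ is reduced. Moreover $K\otimes\widetilde M\cong\C(x)\otimes_KK[y]$ is free of rank $m!$ over it. It remains to note that $\T$ is finite and torsion free over $\mathcal O$.
\end{proof}

Let $\tau$ be the shift, $\tau g(u)=g(tu)\tau$. A closed point $\xi\in X$ gives values to all coefficients of the $D_a$, and hence a scalar operator
\[
\D_\xi=\sum_{a=0}^n(-q^{n+1})^aD_a(u)\,\tau^a.
\]
It has degree $m$ in $u$. By (C5), the coefficients of $u^0$ and of $u^m$ in it are
\begin{equation}\label{eq:indicial}
\prod_{i=1}^n(1-t^{\nu_i+n+1-i}\tau)\qquad\text{and}\qquad x_1\cdots x_m\prod_{i=1}^n(1-t^{\lambda_i+n+1-i}\tau).
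\end{equation}

\begin{lemma}\label{lem:kernel}
The kernel of $\D_\xi$ in $\C(u)$ has dimension $n$ over $\C(u^\ell)$.
\end{lemma}

\begin{proof}
Regard $\tau$ at first as a formal symbol. By \eqref{eq:Koszul}, the vanishing in (C1), and Lemma \ref{lem:fusion},
\[
\Big(\sum_{a=0}^n(-1)^aT_a\tau^a\Big)\Big(\sum_{b=0}^kT'_b\tau^b\Big)=1+(-1)^nT_n(u)T'_k(t^nu)\tau^\ell=1+(-1)^ncc'(\chi\tau)^\ell.
\]
Also $T_a\tau^a=\chi^{-1}D_a(\chi\tau)^a$. Substituting $q^{n+1}\chi^{-1}\tau$ for $\tau$, we get $\chi^{-1}\D_\xi\D'=1-C\tau^\ell$. Here $C$ is a constant, and $\D'$ has order $k$ and is regular at $u=0$. Setting $u=0$ and using \eqref{eq:indicial} gives $C=1$.

On $\C(u)$ we have $\tau^\ell=1$, so $\D_\xi\D'=0$ there. This space has dimension $\ell=n+k$ over $\C(u^\ell)$. The kernels of the two factors have dimensions at most their orders $n$ and $k$, so both bounds are attained.
\end{proof}

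\subsection{Smoothness of the Spectrum}

An \emph{orbit} will mean a set $\{u_0,tu_0,\dots,t^{\ell-1}u_0\}$ with $u_0\neq0$. Let $\mathfrak m_\xi\subset\T$ be the maximal ideal of $\xi$.

\begin{proposition}\label{prop:smooth}
Assume that one of the following holds:
\begin{enumerate}
\item[(a)] at the point $\xi$, the polynomial $\chi$ does not vanish on a whole orbit;
\item[(b)] $\lambda=0$ and $k\geqslant\nu_1\geqslant\dots\geqslant\nu_n\geqslant0$.
\end{enumerate}
Then $X$ is smooth at $\xi$, and $\dim\widetilde M/\mathfrak m_\xi\widetilde M=m!$.
\end{proposition}

\begin{proof}
\underline{\textit{Step I:}} Attach a rational curve to every point $\xi$. In the basis $1,u,\dots,u^{\ell-1}$, the kernel of $\D_\xi$ is a morphism $f_\xi\colon\mathbb P^1\to\mathrm{Gr}(n,\ell)$, where $u^\ell$ is the coordinate on $\mathbb P^1$. Let $d(\xi)$ be its degree.

Let $I,J\subset\{0,\dots,\ell-1\}$ be the sets of residues of the numbers $-(\nu_i+n+1-i)$ and $-(\lambda_i+n+1-i)$ respectively, and let $\Sigma I$, $\Sigma J$ be their sums. By \eqref{eq:indicial}, the order at $0$ of a solution lies in $I$ modulo $\ell$, and its degree lies in $J$ modulo $\ell$. So $f_\xi(0)$ lies in the Schubert cell $\Omega_I$ of spaces of polynomials with set of orders $I$. Likewise $f_\xi(\infty)$ lies in the opposite cell $\Omega^J$ of spaces with set of degrees $J$.

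Let $y_1,\dots,y_n$ be a $\C[u^\ell]$-basis of the polynomial solutions, and put $\Wr(u)=\det(y_i(t^{j-1}u))$. Compute with local bases at $0$ and at $\infty$. The leading coefficients are nonzero Vandermonde determinants, so $\Wr$ has order $\Sigma I$ at $0$ and degree $\ell d(\xi)+\Sigma J$.

The Wronskian of $y_1,\dots,y_n,y$ is an operator in $y$ of order $n$ with the same kernel as $\D_\xi$. Hence $\D_\xi$ is this operator multiplied by a rational function $\varrho(u)$. Comparing the coefficients of $\tau^n$ and $\tau^0$, we find that up to nonzero constants
\begin{equation}\label{eq:Wr}
\chi(t^{-1}u)=\varrho(u)\Wr(u),\qquad\chi(u)=\varrho(u)\Wr(tu).
\end{equation}
Thus $\varrho(tu)$ is proportional to $\varrho(u)$, and the zeros and poles of $\varrho$ in $\C^*$ form whole orbits. Under condition (a) it has no such zeros. Counting roots in \eqref{eq:Wr} then gives
\begin{equation}\label{eq:degree}
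m\leqslant\ell d(\xi)+\Sigma J-\Sigma I,
\end{equation}
with equality exactly when $\varrho$ is a monomial.

\underline{\textit{Step II:}} Compute the degree. Call $\xi$ \emph{generic} if each orbit contains at most one root of $\chi$. Such points are dense by Lemma \ref{lem:generic}. We claim that \eqref{eq:degree} is an equality for them.

Otherwise $\varrho$ has a pole in $\C^*$, and $\Wr$ vanishes on an orbit. Choose $u_0$ in this orbit with $D_n(t^pu_0)\neq0$ for $0\leqslant p\leqslant\ell-2$. Some nontrivial $\C$-linear combination $y$ of the $y_i$ vanishes at $u_0,\dots,t^{n-1}u_0$. By the recurrence $\D_\xi y=0$, it vanishes on the whole orbit. Then $y/(u^\ell-u_0^\ell)$ is a polynomial solution, contrary to the choice of the $y_i$.

So all generic points have the same degree $d$, given by $m=\ell d+\Sigma J-\Sigma I$. For $N\geqslant d(\xi)$, the polynomial solutions of degree less than $\ell(N+1)$ form a space of dimension $n(N+1)-d(\xi)$. The dimension of a kernel is upper semicontinuous. Therefore $d(\xi)\leqslant d$ everywhere, and $X^\circ=\{\xi:d(\xi)=d\}$ is open.

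In case (a), $\xi\in X^\circ$ by \eqref{eq:degree}. In case (b) we have $\Sigma J-\Sigma I=m$, so $d=0$ and $X^\circ=X$.

\underline{\textit{Step III:}} Embed $X^\circ$ in a smooth variety. The space of morphisms $\mathbb P^1\to\mathrm{Gr}(n,\ell)$ of degree $d$ is smooth of dimension $\ell d+nk$, because the tangent bundle of the Grassmannian is globally generated. Let $\mathcal M$ be its subscheme defined by $f(0)\in\Omega_I$ and $f(\infty)\in\Omega^J$. A general pair of flags is $GL_\ell$-conjugate to our opposite pair. So by Kleiman's transversality theorem, $\mathcal M$ is smooth of dimension $\ell d+\Sigma J-\Sigma I=m$.

On the reduced scheme $X^\circ$, the solutions of degree less than $\ell(d+1)$ form a vector bundle. Their values span $f_\xi$ at every point of $\mathbb P^1$. Hence $\xi\mapsto f_\xi$ is a morphism $X^\circ\to\mathcal M$.

Conversely, take the Wronskian operator of $f\in\mathcal M$ and divide it by the lowest term of its coefficient of $\tau^0$. That term has order $\Sigma I$, so the result depends regularly on $f$. For $f=f_\xi$ it equals $\D_\xi$ when $\xi$ is generic, and hence for all $\xi\in X^\circ$. The coefficients of $\D_\xi$, together with $(x_1\cdots x_m)^{-1}$, generate $\T$. So $X^\circ\to\mathcal M$ is injective on tangent spaces. As $X$ has pure dimension $m$, we conclude that $X^\circ$ is smooth.

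Finally, $\widetilde M$ is free over $\mathcal O$, so it is a maximal Cohen--Macaulay $\T$-module. Such a module is locally free on the smooth locus. Its rank is $m!$ by Lemma \ref{lem:generic}.
\end{proof}

\section{Double Affine Hecke Algebra and the Cyclic Vector}

\subsection{Hamiltonians as Central Elements}

Let $\widehat\He$ be the affine Hecke algebra, that is, the Hecke quotient of the group algebra of $m$-strand braids in the annulus. It is generated by $\sigma_1,\dots,\sigma_{m-1}$ and $\pi^{\pm1}$, where the rotation $\pi$ moves each strand to the next position. The basis theorem for the affine HOMFLYPT skein category \cite{BSW,MS} says that
\[
\mathcal A=\widehat\He\otimes\Sk(\text{annulus}),
\]
where the second factor is central and consists of links near the inner boundary. These links act on $M_\lambda^\nu$ by scalars. Specializing them gives a homomorphism $\mathcal A\to\widehat\He$ through which the action on $M_\lambda^\nu$ factors.

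The double affine Hecke algebra $\HH$ of $GL_m$ at the critical level is generated by $\widehat\He$ and commuting invertible elements $x_1,\dots,x_m$, subject to
\[
\sigma_ix_{i+1}\sigma_i=x_i,\qquad\sigma_ix_j=x_j\sigma_i\quad(j\neq i,i+1),\qquad\pi x_i=x_{i+1}\pi\quad(x_{m+1}=x_1).
\]
Let $\He^x$ be the subalgebra generated by the $\sigma_i$ and the $x_i^{\pm1}$. Put $y_1=\sigma_1\cdots\sigma_{m-1}\pi^{-1}$ and $y_{i+1}=\sigma_i^{-1}y_i\sigma_i^{-1}$. The following properties hold for every value of $q$ \cite{Ch,Ob}.
\begin{enumerate}
\item[(H1)] Multiplication gives $\HH\cong\C[x^{\pm1}]\otimes\widehat\He$, and $\mathcal O$ is central.
\item[(H2)] There is an anti-involution $\varphi$ which fixes each $\sigma_i$ and interchanges $x_i$ with $y_i$. It interchanges $\He^x$ with $\widehat\He$.
\item[(H3)] Over the fraction field of $\mathcal O$, the pair $\He^x\subset\HH$ becomes $\C(x)\rtimes\mathfrak S_m\subset\C(x)[p_1^{\pm1},\dots,p_m^{\pm1}]\rtimes\mathfrak S_m$, where the $p_i$ and the $x_j$ all commute.
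\end{enumerate}
By (H1), we have $\widetilde M=\HH\otimes_{\widehat\He}M=\He^x\otimes_{\He_m}M$.

\begin{lemma}\label{lem:central}
Every element of $\T$ acts on $\widetilde M$ as a central element of $\HH$.
\end{lemma}

\begin{proof}
Let $\delta=\sum_{|I|=r}x^I\gamma_I(\Lambda^a)$, regarded as an element of $\HH$ through $\mathcal A\to\widehat\He$, with the $x^I$ on the left. Conjugation by $\pi$ shifts $I$ cyclically in both factors, so $\delta$ commutes with $\pi$. For a Laurent polynomial $g$, let $g'$ be obtained by interchanging $x_i$ and $x_{i+1}$. Then in $\HH$
\[
\sigma_ig=g'\sigma_i+zx_i\,\frac{g-g'}{x_i-x_{i+1}}.
\]
With this formula, the equation $\sigma_i\delta=\delta\sigma_i$ multiplied by $x_i-x_{i+1}$ becomes \eqref{eq:exchange}. So $\delta$ commutes with $\widehat\He$, and $\varphi(\delta)$ commutes with $\He^x$.

By (H3), $\varphi(\delta)$ is a symmetric element of $\C(x)[p^{\pm1}]$, and is therefore central. Hence $\delta$ is central. It acts as the coefficient of $u^r$ in $D_a(u)$ on $1\otimes M$. Both operators commute with the $x_i$, so they agree on $\widetilde M$.
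\end{proof}

\begin{lemma}\label{lem:dim}
Let $L$ be a finite-dimensional $\HH$-module on which the eigenvalues of the $x_i$ lie among $\ell-1$ consecutive powers of $t$. Then $m!$ divides $\dim L$.
\end{lemma}

\begin{proof}
Denote these powers, in order, by letters $e_1,\dots,e_{\ell-1}$. For a word of length $m$, let $\ch$ be the dimension of the corresponding generalized eigenspace of $(x_1,\dots,x_m)$. Set $\ch=0$ on words of other lengths, and extend it linearly.

We use two known properties of characters of finite-dimensional $\He^x$-modules (\cite[Section 2]{KL}, through the isomorphism of \cite{BK}). First, $\ch$ vanishes on the ideal of Serre relations of the graph which joins eigenvalues with ratio $t^{\pm1}$. Second, $\ch(e_1^{m_1}e_2^{m_2}\cdots)$ is divisible by $m_1!\,m_2!\cdots$.

One power of $t$ is omitted, so the graph has type $A_{\ell-1}$. Thus $\ch$ is a functional on $U(\mathfrak n)$, where $\mathfrak n$ is the Lie algebra of strictly upper triangular $\ell\times\ell$ matrices. The action of $\pi$ shows that $\ch$ is invariant under rotation of words, so it is a trace.

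Let $\ch'$ be the average of $\ch$ over all permutations of the positions in a word. It factors through the abelianization of $U(\mathfrak n)$. A general $y\in\mathfrak n$ is conjugate, by a unipotent upper triangular matrix, to its superdiagonal part $\bar y$. Hence
\[
\ch(y^j)=\ch(\bar y^j)=\ch'(\bar y^j)=\ch'(y^j).
\]
The powers $y^j$ span $U(\mathfrak n)$, so $\ch=\ch'$. Therefore the $m!/(m_1!\,m_2!\cdots)$ rearrangements of a word all have the same multiplicity, and together they contribute a multiple of $m!$.
\end{proof}

\subsection{Proof of Theorem \ref{th:cyclic}}

We may assume that $W\neq0$, that $\mu_n=0$, and that $|\nu|=|\lambda|+m$ with $m=|\mu|$. If $m\leqslant1$, then $\dim W=1$, so let $m\geqslant2$. By Lemma \ref{lem:web}, the $H_{a,r}(0)$ are, up to scalars, the coefficients of $T_a(u)$ for the chain with one hole, colored $\mu$, and with inner color $\lambda$.

\underline{\textit{Step I:}} Split the hole into $m$ strands. Let $U=\Hom(V^{\otimes m},V_\mu)$ and $M=M_\lambda^\nu$. By (C1), $U$ is a simple right $\He_m$-module and $W=U\otimes_{\He_m}M$. Make $U$ a right $\He^x$-module by sending $x_1$ to $1$, so that $x_{j+1}$ goes to the braid $\sigma_j^{-1}\cdots\sigma_1^{-2}\cdots\sigma_j^{-1}$. Then
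\[
W=U\otimes_{\He^x}\widetilde M,
\]
and $\T$ acts on $W$ by Lemma \ref{lem:central}. By (C5), $\mathcal O$ acts by evaluation at the numbers $t^{-c}$, where $c$ runs over the contents of the boxes of $\mu$. These contents satisfy $1-n\leqslant c\leqslant k-1$.

We claim that the image of $\T$ in $\End W$ is generated by the $H_{a,r}(0)$. To compute the action of $T_a(u)$, we insert the $x_i$ as braids above all layers. Write $\alpha=\alpha_1\cdots\alpha_j$ and $\beta=\beta_1\cdots\beta_j$. For one layer,
\begin{multline*}
(\alpha+u\beta)(\alpha_{j+1}+ux_{j+1}\beta_{j+1})-(1+ux_{j+1})(\alpha\alpha_{j+1}+u\beta\beta_{j+1})\\
=u(\beta-x_{j+1}\alpha)(\alpha_{j+1}-\beta_{j+1}).
\end{multline*}
The last factor is $z$ times the smoothing. After smoothing, the right hand side is $uz(\sigma_j^{-1}\cdots\sigma_1^{-1}-x_{j+1}\sigma_j\cdots\sigma_1)=0$. By induction on $j$, a layer equals
\[
\frac{\chi(u)}{1+u}\,(\alpha_1\cdots\alpha_m+u\beta_1\cdots\beta_m).
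\]
This tangle commutes with all braids on the $m$ strands, so we can treat the layers one after another, from the top down. Thus $T_a(u)$ acts on $W$ as a nonzero scalar polynomial times the $T_a(u)$ of the chain with one hole. This proves the claim.

By Nakayama's lemma, it now suffices to prove that $\dim W/\mathfrak m_\xi W\leqslant1$ for every $\xi\in X$.

\underline{\textit{Step II:}} Pass to a simple module. We have $W/\mathfrak m_\xi W=U\otimes_{\He^x}L$, where $L=\widetilde M/\mathfrak m_\xi\widetilde M$. Suppose that this space is nonzero. Then $\xi$ lies over the point of $\operatorname{Spec}\mathcal O$ found in Step I, which involves at most $\ell-1$ consecutive powers of $t$. By Proposition \ref{prop:smooth}(a), $\dim L=m!$. By Lemma \ref{lem:dim}, applied to submodules, $L$ is a simple $\HH$-module.

\underline{\textit{Step III:}} Apply the duality. Use $\varphi$ to turn the right modules $U$ and $L^*$ into a left $\widehat\He$-module $U'$ and a simple left $\HH$-module $L'$. Then
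\[
(U\otimes_{\He^x}L)^*=\Hom_{\He^x}(U,L^*)=\Hom_{\widehat\He}(U',L').
\]
Simple $\He_m$-modules are self-dual, so $U'\cong\Hom(V_\mu,V^{\otimes m})=M_0^\mu$ over $\He_m$. On $U'$ we have $y_1=1$. As a braid, $y_1$ takes the first strand around the inner boundary, on the inner side of all other strands. So it acts on $M_0^\mu$ by a nonzero scalar. After twisting $U'$ and $L'$ by an automorphism of $\HH$ that rescales $\pi$, we may therefore assume that $U'=M_0^\mu$. Then
\[
\Hom_{\widehat\He}(U',L')=\Hom_{\HH}\big(\widetilde M_0^\mu,L'\big).
\]

Now apply Section \ref{sec:chains} and Lemma \ref{lem:central} to the pair $(0,\mu)$ in place of $(\lambda,\nu)$. The center of $\HH$ acts on $L'$ by scalars. So if nonzero homomorphisms $\widetilde M_0^\mu\to L'$ exist, they all factor through a single fiber $\widetilde M_0^\mu/\mathfrak m_{\xi'}\widetilde M_0^\mu$. By Proposition \ref{prop:smooth}(b), this fiber has dimension $m!$. Two independent homomorphisms to the simple module $L'$ would map it onto $L'\oplus L'$, which has dimension $2\,m!$. Hence $\dim W/\mathfrak m_\xi W\leqslant1$. This proves Theorem \ref{th:cyclic}, and with it Theorem \ref{th:main}. \qed

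\section{Discussion and Future Directions}

The parameter $s$ connects the two halves of the proof: we obtain cyclicity at $s=0$ and normality on the circle $|s|=1$. The argument shows that the exceptional values of $s$ are algebraic, but it does not locate them. It would be useful to know whether all exceptional values on the circle are roots of unity.

Theorem \ref{th:main} removes the freedom to mix multiplicity indices by unitary matrices. Once $s$ and the order of the three edges at each vertex are chosen, the quantum $6j$-symbols of $SU(n)$ become numbers defined up to phases. Formulas for these numbers, and their behavior as $k\to\infty$, are natural next problems.

Finally, Theorem \ref{th:commute} applies to every network, whereas we proved completeness only for the family built from pairs of pants. The spectra of the Hamiltonians of other networks on conformal blocks are not treated here.

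\begin{thebibliography}{BHMV}

\bibitem[AOS]{AOS} S.~Arthamonov, N.~Ovenhouse, M.~Shapiro, \emph{Noncommutative networks on a cylinder}, arXiv:2008.02889.

\bibitem[Be]{Be} G.~Bellamy, \emph{Endomorphisms of Verma modules for rational Cherednik algebras}, Transform. Groups 19 (2014).

\bibitem[Bl]{Bl} C.~Blanchet, \emph{Hecke algebras, modular categories and 3-manifolds quantum invariants}, Topology 39 (2000).

\bibitem[BHMV]{BHMV} C.~Blanchet, N.~Habegger, G.~Masbaum, P.~Vogel, \emph{Topological quantum field theories derived from the Kauffman bracket}, Topology 34 (1995).

\bibitem[BK]{BK} J.~Brundan, A.~Kleshchev, \emph{Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras}, Invent. Math. 178 (2009).

\bibitem[BSW]{BSW} J.~Brundan, A.~Savage, B.~Webster, \emph{On the definition of quantum Heisenberg category}, Algebra Number Theory 14 (2020).

\bibitem[CKM]{CKM} S.~Cautis, J.~Kamnitzer, S.~Morrison, \emph{Webs and quantum skew Howe duality}, Math. Ann. 360 (2014).

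\bibitem[CS]{CS} L.~Chekhov, M.~Shapiro, \emph{Darboux coordinates for symplectic groupoid and cluster algebras}, arXiv:2003.07499.

\bibitem[Ch]{Ch} I.~Cherednik, \emph{Double Affine Hecke Algebras}, Cambridge University Press, 2005.

\bibitem[CFRS]{CFRS} A.~Chervov, G.~Falqui, V.~Rubtsov, A.~Silantyev, \emph{Algebraic properties of Manin matrices II: $q$-analogues and integrable systems}, Adv. in Appl. Math. 60 (2014).

\bibitem[CPV]{CPV} N.~Cramp\'e, L.~Poulain d'Andecy, L.~Vinet, \emph{The missing label of $\mathfrak{su}_3$ and its symmetry}, arXiv:2110.03521.

\bibitem[EG]{EG} P.~Etingof, V.~Ginzburg, \emph{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. 147 (2002).

\bibitem[GSV]{GSV} M.~Gekhtman, M.~Shapiro, A.~Vainshtein, \emph{Poisson geometry of directed networks in an annulus}, J. Eur. Math. Soc. 14 (2012).

\bibitem[GK]{GK} A.~Goncharov, R.~Kenyon, \emph{Dimers and cluster integrable systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

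\bibitem[IK]{IK} A.~Isaev, A.~N.~Kirillov, \emph{Bethe subalgebras in Hecke algebra and Gaudin models}, arXiv:1302.6495.

\bibitem[JW]{JW} L.~Jeffrey, J.~Weitsman, \emph{Bohr--Sommerfeld orbits in the moduli space of flat connections and the Verlinde dimension formula}, Comm. Math. Phys. 150 (1992).

\bibitem[KO]{KO} R.~Kenyon, N.~Ovenhouse, \emph{Eigenvalues of matrix products}, arXiv:2407.10786.

\bibitem[KL]{KL} M.~Khovanov, A.~Lauda, \emph{A diagrammatic approach to categorification of quantum groups I}, Represent. Theory 13 (2009).

\bibitem[MM]{MM} S.~Majid, M.~Markl, \emph{Glueing operation for $R$-matrices, quantum groups and link-invariants of Hecke type}, Math. Proc. Cambridge Philos. Soc. 119 (1996).

\bibitem[MS]{MS} Y.~Mousaaid, A.~Savage, \emph{Affinization of monoidal categories}, J. \'Ec. polytech. Math. 8 (2021).

\bibitem[MTV1]{MTV1} E.~Mukhin, V.~Tarasov, A.~Varchenko, \emph{Schubert calculus and representations of the general linear group}, J. Amer. Math. Soc. 22 (2009).

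\bibitem[MTV2]{MTV2} E.~Mukhin, V.~Tarasov, A.~Varchenko, \emph{Bethe algebra of Gaudin model, Calogero--Moser space, and Cherednik algebra}, Int. Math. Res. Not. (2014).

\bibitem[Ob]{Ob} A.~Oblomkov, \emph{Double affine Hecke algebras and Calogero--Moser spaces}, Represent. Theory 8 (2004).

\bibitem[Ov]{Ov} N.~Ovenhouse, \emph{Non-commutative integrability of the Grassmann pentagram map}, Adv. Math. 373 (2020).

\bibitem[Tu1]{Tu1} V.~Turaev, \emph{Skein quantization of Poisson algebras of loops on surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 24 (1991).

\bibitem[Tu2]{Tu2} V.~Turaev, \emph{Quantum Invariants of Knots and 3-Manifolds}, de Gruyter, 1994.

\bibitem[Wei]{Wei} J.~Weitsman, \emph{Integrable systems on $Fl_n\times Fl_n\times Fl_n/\!/SU(n)$ and $SU(n)$ tensor product multiplicities}, arXiv:1809.00748.

\bibitem[We1]{We1} H.~Wenzl, \emph{Hecke algebras of type $A_n$ and subfactors}, Invent. Math. 92 (1988).

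\bibitem[We2]{We2} H.~Wenzl, \emph{$C^*$ tensor categories from quantum groups}, J. Amer. Math. Soc. 11 (1998).

\end{thebibliography}

\end{document}
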